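\documentclass{article}
\usepackage{amssymb,amsmath,latexsym,theorem}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{{\par\addvspace{0.1cm}\noindent\bf Proof. }}{\hfill$\Box$\par\medskip}
\def\a{\alpha}
\def\e{\varepsilon}
\def\Om{\varOmega}
\def\RR{\mathbb{R}}
\def\Mm{Mm^{(\alpha)}}
\def\dist{\mathrm{dist}}
\numberwithin{equation}{section}

\title{\bf Brunn--Minkowski theory for the extreme values of Riesz potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximum of the Riesz potential of a convex body in $\RR^m$ as a function of the body. When the order $\a$ is an integer with $2\le\a\le m-1$, we show that the $\a$-th root of this maximum is concave under Minkowski addition, with equality only for homothetic bodies. No symmetry or smoothness is assumed. This extends the inequality conjectured by Lutwak for dual quermassintegrals of symmetric bodies to all convex bodies. We also show that Minkowski's existence and uniqueness theorem holds, under the classical hypotheses, for the surface area measure weighted by $|y|^{\a-m}$.
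\end{abstract}

\section{Introduction}

Let $\Om$ be a convex body in $\RR^m$ and let $0<\a<m$. The {\em Riesz potential} of $\Om$ of order $\a$ and its extreme value are
\[
V^{(\a)}_\Om(x)=\int_\Om|x-y|^{\a-m}\,d\mu(y),\qquad \Mm(\Om)=\max_{x\in\RR^m}V^{(\a)}_\Om(x).
\]
Following O'Hara \cite{O1}, we call a maximum point an {\em $r^{\a-m}$-center}, or simply a {\em center}. At an interior point $x$, polar coordinates give
\[
V^{(\a)}_\Om(x)=\frac1\a\int_{S^{m-1}}\rho_{\Om-x}(\theta)^\a\,d\sigma(\theta),
\]
where $\rho$ denotes the radial function. So the potential is a multiple of Lutwak's {\em dual quermassintegral} \cite{L} of $\Om-x$, and the centers are the radial centers of Moszy\'nska \cite{M}.

Lutwak conjectured that, for origin-symmetric convex bodies and $\a=2,\dots,m-1$, dual quermassintegrals satisfy a Brunn--Minkowski inequality. Sadovsky and Zhang \cite{SZ} proved this for all real $0<\a\le m$. Much less has been available without symmetry (see \cite{LWZ} for the history). The inequality holds for bodies containing the origin when $\a\le1$ (Xi and Zhang \cite{XZ}), and it is the classical one when $\a=m$. Hadwiger \cite{Ha} proved it for $\a=m+2$, with each body measured from its own centroid. The centroid also replaces symmetry in recent work on the logarithmic Brunn--Minkowski inequality \cite{LSX}.

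We show that in Lutwak's range the right substitute for symmetry is to measure each body from its own $r^{\a-m}$-center. If $\a$ is an integer with $2\le\a\le m-1$, then
\begin{equation}\label{BM}
\Mm(\Om_0+\Om_1)^{1/\a}\ge\Mm(\Om_0)^{1/\a}+\Mm(\Om_1)^{1/\a}
\end{equation}
for {\em all} convex bodies $\Om_0$ and $\Om_1$, with equality if and only if they are homothetic (Theorem \ref{thm_BM}). For symmetric bodies this is Lutwak's inequality. For $\a=2$ it says that the square root of the maximum of the Newton potential is concave. There is also a version for log-concave densities (Corollary \ref{cor_prekopa}).

Next we solve the corresponding Minkowski problem (Theorem \ref{thm_Mink}). For smooth data it is the equation
\begin{equation}\label{MA}
|Dh|^{\a-m}\det\left(\nabla^2h+h\,\mathrm{Id}\right)=f\qquad\mbox{on }S^{m-1}
\end{equation}
for the support function $h$, which is the case $p=1$, $q=\a$ of the $L_p$ dual Minkowski problem \cite{HLYZ,LYZ}. We show that every measure satisfying Minkowski's two classical conditions comes from exactly one convex body. The measure need not be even.

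The proofs rest on one estimate (Theorem \ref{thm_decay}). The potential decreases along segments issuing from a critical point, and the amount of decrease is bounded below by the concavity of O'Hara's {\em renormalized} potential $V^{(0)}_\Om$. We obtain it from the theorem of Guan and Ma on the Christoffel--Minkowski problem, together with an integral identity. Applied to a long body in $\RR^{m+1}$, the monotonicity gives \eqref{BM}, and the lower bound gives the equality case with no regularity assumption.

One step of the argument is that the center is unique for the orders considered. O'Hara conjectured uniqueness for convex bodies and every real $\a$; see \cite{HMP,O1,O2,Sa} for partial results. We do not prove that conjecture, and we do not prove \eqref{BM} for non-integer orders, since our method uses the elementary symmetric function of degree $\a-1$.

\medskip
{\bf Assumption and notation}.

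A {\em convex body} is a compact convex set with non-empty interior. Its support function is $h_\Om$, and $n$ is its outer unit normal, defined almost everywhere on $\partial\Om$. We write $\mu$ for Lebesgue measure, $\sigma$ for hypersurface measure, and $\chi_A$ for the characteristic function of $A$. Second differences are denoted by
\[
\Delta_\xi\,\phi(x)=\phi(x+\xi)+\phi(x-\xi)-2\phi(x).
\]
From Section \ref{sec_decay} on, $\a$ is an integer with $2\le\a\le m-1$. We refer to \cite{Sch} for standard facts on convex bodies.

\section{Potentials of area measures}

In this section $d$ and $k$ are integers with $1\le k\le d-3$, and
\[
q=d-k+1.
\]

\subsection{The Christoffel--Minkowski problem}

\begin{definition}\rm
A {\em gauge} on $\RR^d$ is a convex function $g$ which is positively homogeneous of degree one and positive off the origin. We say that $g$ is {\em $k$-balanced} if
\[
\int_{S^{d-1}}g(\theta)^{-k}\,\theta\,d\sigma(\theta)=0.
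\]
\end{definition}

Let $\sigma_k$ denote the $k$-th elementary symmetric function of the eigenvalues of a matrix. We use the following theorem of Guan and Ma \cite{GM}; for this form of it see also \cite{STW,BIS}.

\begin{theorem}\label{thm_GM}
Let $g$ be a $k$-balanced gauge which is smooth on $S^{d-1}$ and satisfies $\nabla^2g+g\,\mathrm{Id}>0$ there. Then there is a convex function $u$ on $\RR^d$, positively homogeneous of degree one and smooth off the origin, such that
\[
\sigma_k(D^2u)=g^{-k}\qquad\mbox{on }\RR^d\setminus\{0\}.
\]
\end{theorem}

In geometric terms, $g^{-k}d\sigma$ is a multiple of the $k$-th area measure of the convex body with support function $u$. The next lemma lets us keep the balance condition when we approximate. It holds in any dimension.

\begin{lemma}\label{lem_balance}
Let $g$ be a $k$-balanced gauge, and for small $v$ put
\[
b(v)=\int(g(\theta)+v\cdot\theta)^{-k}\,\theta\,d\sigma(\theta).
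\]
If continuous vector fields $b_j$ converge to a positive multiple of $b$, uniformly near $0$, then there are $v_j\to0$ with $b_j(v_j)=0$ for all large $j$.
\end{lemma}
\begin{proof}
Since $b(0)=0$, for small $v\ne0$ we have
\[
v\cdot b(v)=\int\left((g+v\cdot\theta)^{-k}-g^{-k}\right)v\cdot\theta\,d\sigma<0.
\]
On any fixed small sphere $|v|=\eta$ we therefore have $v\cdot b_j(v)<0$ for large $j$. By Brouwer's theorem, $b_j$ has a zero inside that sphere.
\end{proof}

\subsection{An integral identity}

\begin{definition}\rm
A locally Lipschitz function $w:(0,\infty)\to[0,\infty)$ is {\em admissible} if $w$ is non-increasing and $r^qw(r)$ is non-decreasing and bounded. Its {\em kernel} is
\[
\kappa(Y)=\int_{|Y|}^\infty r\,w(r)\,dr\qquad(Y\in\RR^d).
\]
\end{definition}

For admissible $w$ we have $0\le-rw'\le qw\le Cr^{-q}$ almost everywhere. Hence $\kappa=O(|Y|^{2-q})$ and $D^2\kappa=O(|Y|^{-q})$.

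\begin{proposition}\label{prop_concave}
Let $g$ be a $k$-balanced gauge and $\kappa$ the kernel of an admissible function. Then for all $X,\xi\in\RR^d$,
\begin{equation}\label{concave}
\int_{\RR^d}g(Y)^{-k}\,\Delta_\xi\kappa(Y-X)\,d\mu(Y)\le0.
\end{equation}
\end{proposition}
\begin{proof}
(1) We begin with two reductions. The integral converges absolutely, because $k+(q-2)=d-1$ and $k+q=d+1$. It is therefore continuous under uniform convergence of $g$ on the sphere. Every gauge is such a limit of smooth gauges with $\nabla^2g+g\,\mathrm{Id}>0$. By Lemma \ref{lem_balance}, these can be balanced by adding linear functions that tend to $0$. So we may assume that $g^{-k}=\sigma_k(D^2u)$ as in Theorem \ref{thm_GM}.

The function $\min\{w,w(\e)\}$ is again admissible. Its kernel lies between $0$ and $\kappa$, and equals $\kappa$ for $|Y|\ge\e$. Letting $\e\to0$, we may assume that $w$ is constant near $0$, so that $\kappa$ is of class $C^{1,1}$.

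Fix a point $X$ and a unit vector $e$. Put
\[
Z=Y-X,\qquad r=|Z|,\qquad \theta=Z/r,\qquad t=\theta\cdot e.
\]
The second derivative of $\kappa$ at $Z$ in the direction $e$ is $-(w+rw't^2)$. A second difference is a positive average of second derivatives, so it suffices to prove that
\begin{equation}\label{goal}
\int_{\RR^d}\sigma_k(D^2u)\,(w+rw't^2)\,d\mu(Y)\ge0.
\end{equation}

(2) Using the generalized Kronecker symbol and the summation convention, define
\[
T^i_j=\frac1{k!}\,\delta^{i\,i_1\dots i_k}_{j\,j_1\dots j_k}\,u_{i_1j_1}\cdots u_{i_kj_k},\qquad
T^{ii'}_{jj'}=\frac1{k!}\,\delta^{i\,i'i_1\dots i_k}_{j\,j'j_1\dots j_k}\,u_{i_1j_1}\cdots u_{i_kj_k}.
\]
Third derivatives of $u$ are symmetric, so $\partial_iT^i_j=0$ and $\partial_iT^{ii'}_{jj'}=0$ off the origin (compare \cite{R}).

At a point $Y\ne0$ let $\lambda_1,\dots,\lambda_d\ge0$ be the eigenvalues of $D^2u$, and choose an orthonormal eigenbasis. For a $k$-element set $I\subset\{1,\dots,d\}$ put $\lambda_I=\prod_{i\in I}\lambda_i$. Let $P=P_I$ be the orthogonal projection onto the span of the eigenvectors with index outside $I$. It has rank $d-k=q-1$. Evaluating in the eigenbasis, we find $\sigma_k(D^2u)=\sum_I\lambda_I$ and
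\[
T^i_j=\sum_I\lambda_IP_{ij},\qquad
T^{ii'}_{jj'}=\sum_I\lambda_I\left(P_{ij}P_{i'j'}-P_{ij'}P_{i'j}\right).
\]
For each $I$ put
\[
a=|P\theta|^2,\qquad b=P\theta\cdot e,\qquad c=|Pe|^2,
\]
and write $\langle\phi\rangle=\int_{\RR^d}\sum_I\lambda_I\,\phi\,d\mu(Y)$.

The three functions
\[
T^i_j\,\partial_i(wZ_j),\qquad T^i_j\,\partial_i\big(w\,(Z\cdot e)\,e_j\big),\qquad T^{ii'}_{jj'}\,\partial_i\big(wZ_j\,e_{i'}e_{j'}\big)
\]
are divergences. The tensors are homogeneous of degree $-k$. Hence the flux through the sphere $|Y|=R$ is $O(R^{d-1-k})$ as $R\to0$, and $O(R^{d-k-q})=O(R^{-1})$ as $R\to\infty$. So all three integrals vanish. Since $\partial_i(wZ_j)=w\,\delta_{ij}+rw'\theta_i\theta_j$, this gives
\begin{align}
\langle rw'a\rangle&=-(q-1)\langle w\rangle,\label{id1}\\
\langle rw'tb\rangle&=-\langle wc\rangle,\label{id2}\\
\langle rw'(ac-b^2)\rangle&=-(q-2)\langle wc\rangle.\label{id3}
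\end{align}

(3) Let $G\ge0$ be the Gram determinant of the vectors $\theta-P\theta$ and $e-Pe$:
\[
G=(1-a)(1-c)-(t-b)^2=(1-c)-t^2-a+2tb+(ac-b^2).
\]
Multiplying by $-rw'$ and using \eqref{id1}--\eqref{id3}, we get
\[
\langle-rw'G\rangle=\langle-rw'(1-c)+rw't^2\rangle-(q-1)\langle w\rangle+q\langle wc\rangle.
\]
Equivalently,
\begin{equation}\label{identity}
\langle w+rw't^2\rangle=\langle-rw'G\rangle+\langle(rw'+qw)(1-c)\rangle.
\end{equation}
Both terms on the right are non-negative because $w$ is admissible. This proves \eqref{goal}.
\end{proof}

\begin{remark}\rm
Formulae \eqref{id1} and \eqref{id2} are first variation formulae of the kind used for stationary varifolds \cite{A}. The case $w=r^{-q}$ of the proposition is closely related to Goodey and Weil's representation of mean section bodies by area measures \cite{GW}. The freedom to perturb $w$ is what will give the equality case of \eqref{BM}.
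\end{remark}

\section{Decay of the potential away from its center}\label{sec_decay}

\subsection{Basic properties}

The facts below are elementary; see \cite[Section 2]{O1}. The proofs there use only polar coordinates and the divergence theorem, so they apply to every convex body.

Since $\a>1$, the potential $V^{(\a)}_\Om$ is of class $C^1$ on $\RR^m$, and
\begin{equation}\label{gradient}
\nabla V^{(\a)}_\Om(x)=(m-\a)\int_\Om|x-y|^{\a-m-2}(y-x)\,d\mu(y).
\end{equation}
It tends to $0$ at infinity, so a center exists. If $x$ is not an interior point, then $\Om$ lies on one side of a hyperplane through $x$, and \eqref{gradient} is non-zero. Thus all critical points are interior points. At an interior point we also have
\begin{align}
\nabla V^{(\a)}_\Om(x)&=-\int_{\partial\Om}|x-y|^{\a-m}\,n\,d\sigma(y),\label{bdry1}\\
\a\,V^{(\a)}_\Om(x)&=\int_{\partial\Om}|x-y|^{\a-m}\,(y-x)\cdot n\,d\sigma(y).\label{bdry2}
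\end{align}
The integral of a radially decreasing function over a set of given volume is largest for a centered ball. Hence
\[
|V^{(\a)}_{\Om}-V^{(\a)}_{\Om'}|\le C\mu(\Om\triangle\Om')^{\a/m},
\]
and $\Mm$ is continuous in the Hausdorff metric.

The {\em renormalized potential} of order $0$ is defined at an interior point by
\[
V^{(0)}_\Om(x)=\int_{\Om\setminus B_\delta(x)}|x-y|^{-m}\,d\mu(y)+\sigma(S^{m-1})\log\delta
=\int_{S^{m-1}}\log\rho_{\Om-x}\,d\sigma,
\]
where $B_\delta(x)$ is any ball about $x$ contained in $\Om$. Formula \eqref{bdry1} holds for $\a=0$ as well, so both potentials are smooth in the interior. For $t>0$,
\begin{equation}\label{scaling}
V^{(\a)}_{t\Om}(x)=t^\a V^{(\a)}_\Om(x/t),\qquad V^{(0)}_{t\Om}(x)=V^{(0)}_\Om(x/t)+\sigma(S^{m-1})\log t.
\end{equation}

\begin{lemma}\label{lem_V0}
If convex bodies $A$ and $B$ contain $0$ in their interiors, then
\[
2V^{(0)}_{(A+B)/2}(0)\ge V^{(0)}_A(0)+V^{(0)}_B(0),
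\]
with equality only if $A=B$. In particular, $V^{(0)}_\Om$ is strictly concave in the interior of $\Om$.
\end{lemma}
\begin{proof}
We have $\rho_{(A+B)/2}\ge(\rho_A+\rho_B)/2\ge\sqrt{\rho_A\rho_B}$, and the last inequality is strict wherever $\rho_A\ne\rho_B$. For the second statement take two translates of $\Om$.
\end{proof}

\subsection{Comparison with the renormalized potential}

\begin{theorem}\label{thm_decay}
There is a constant $c=c(m,\a)>0$ with the following property. Let $\Om$ be a convex body in $\RR^m$, let $x_0$ be a critical point of $V^{(\a)}_\Om$, and let $x_1$ be an interior point of $\Om$. Put $x_\lambda=(1-\lambda)x_0+\lambda x_1$. Then $V^{(\a)}_\Om(x_\lambda)$ is non-increasing on $0\le\lambda\le1$, and
\begin{multline}\label{decay}
V^{(\a)}_\Om(x_0)-V^{(\a)}_\Om(x_1)\\
\ge c\,\dist(x_1,\partial\Om)^\a\left(2V^{(0)}_\Om(x_{1/2})-V^{(0)}_\Om(x_{1/4})-V^{(0)}_\Om(x_{3/4})\right).
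\end{multline}
\end{theorem}
\begin{proof}
We may assume that $x_0=0$. Put $k=\a-1$ and $d=m+1$, so that $1\le k\le d-3$ and $q=m-\a+3$. Let $g$ be the gauge with $\Om=\{g\le1\}$, so that $g=1/\rho_\Om$ on the sphere. In polar coordinates \eqref{gradient} reads
\[
\nabla V^{(\a)}_\Om(0)=\frac{m-\a}{k}\int_{S^{m-1}}g^{-k}\,\theta\,d\sigma.
\]
Hence $g$ is $k$-balanced on $\RR^m$.

\smallskip
(1) We first apply Proposition \ref{prop_concave} to a long cylinder over $\Om$. For $R\ge2$, and $v\in\RR^m$ so small that $|v\cdot y|\le g(y)/2$ for all $y$, consider the gauge
\[
g_{R,v}(y,z)=\max\{g(y),|z|/R\}+v\cdot y\qquad((y,z)\in\RR^m\times\RR).
\]
It is even in $z$, so the last component of its balance integral vanishes. The other components form the vector
\[
b_R(v)=\int_{S^{m-1}}\int_\RR g_{R,v}(\theta,z)^{-k}\,\theta\,(1+z^2)^{(k-m-2)/2}\,dz\,d\sigma(\theta).
\]
As $R\to\infty$, this converges uniformly in $v$ to a positive multiple of the field $b$ of Lemma \ref{lem_balance}. So there are $v_R\to0$ such that $g_R=g_{R,v_R}$ is $k$-balanced for large $R$.

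Let $\kappa$ be the kernel of an admissible function on $\RR^{m+1}$, and let $x,\xi\in\RR^m$. Apply \eqref{concave} to $g_R$ at the point $(x,R)$ with increment $(\xi,0)$, and substitute $z=R+\tau$:
\[
\int_{\RR^m}\int_\RR g_R(y,R+\tau)^{-k}\,\Delta_{(\xi,0)}\kappa(y-x,\tau)\,d\tau\,d\mu(y)\le0.
\]
As $R\to\infty$, $g_R(y,R+\tau)$ tends to $\max\{g(y),1\}$. To dominate the integrand, note that $g_R(y,R+\tau)^{-k}$ is at most $C|y|^{-k}$ everywhere, and at most $C$ for $|\tau|\le1$. The second difference of $\kappa$ is locally integrable, bounded for $|\tau|\ge1$, and $O(|(y,\tau)|^{-q})$ at infinity. Since $k<m$ and $k+q=m+2$, dominated convergence applies. With $\bar\kappa(y)=\int_\RR\kappa(y,\tau)\,d\tau$ we obtain
\[
\int_{\RR^m}\max\{g(y),1\}^{-k}\,\Delta_\xi\bar\kappa(y-x)\,d\mu(y)\le0.
\]
Now $\max\{g,1\}^{-k}=k\int_1^\infty\chi_{t\Om}\,t^{-\a}\,dt$. By Fubini's theorem,
\begin{equation}\label{layers}
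\int_1^\infty t^{-\a}\,\Delta_\xi(\chi_{t\Om}*\bar\kappa)(x)\,dt\le0.
\end{equation}

(2) Next we choose the kernel. For $\delta>0$ let
\[
w(r)=r^{-q}\left(1-\frac q{q+\a}\min\left\{1,\left(\frac\delta r\right)^\a\right\}\right).
\]
Clearly $r^qw$ is positive, bounded and non-decreasing. The function $w$ decreases for $r<\delta$, and for $r>\delta$ we have
\[
w'=-qr^{-q-1}\left(1-(\delta/r)^\a\right)\le0.
\]
So $w$ is admissible. Since $q-2=m+1-\a$ and $q+\a-2=m+1$, integration in $\tau$ shows that $\bar\kappa$ is a positive multiple of
\[
|y|^{\a-m}-c_0\,\delta^\a\,\psi(y).
\]
Here $c_0>0$ depends only on $m$ and $\a$, the function $\psi$ is locally integrable, and $\psi(y)=|y|^{-m}$ for $|y|\ge\delta$.

Suppose that $B_\delta(x')\subset\Om$. For $t\ge1$ this ball also lies in $t\Om$. Hence $(\chi_{t\Om}*\psi)(x')$ differs from $V^{(0)}_{t\Om}(x')$ by a constant independent of $x'$.

Let $x$ be an interior point and $\delta<\dist(x,\partial\Om)$. Put
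\[
\varphi(s)=V^{(\a)}_\Om(sx),\qquad\varphi_0(s)=V^{(0)}_\Om(sx).
\]
These functions are smooth near $[0,1]$. Take $\xi=\e x$ in \eqref{layers}, with $\e$ small. By \eqref{scaling},
\[
\int_1^\infty\left(\Delta_{\e/t}\,\varphi(1/t)-c_0\,\delta^\a t^{-\a}\Delta_{\e/t}\,\varphi_0(1/t)\right)dt\le0.
\]
Divide by $\e^2$, let $\e\to0$, and substitute $s=1/t$. Since $\varphi'(0)=0$, the result is
\begin{equation}\label{slope}
\varphi'(1)=\int_0^1\varphi''(s)\,ds\le c_0\,\delta^\a\int_0^1s^\a\varphi_0''(s)\,ds.
\end{equation}
By continuity this also holds for $\delta=\dist(x,\partial\Om)$.

\smallskip
(3) Finally let $\varphi$ and $\varphi_0$ be formed with $x=x_1$, and put $\delta=\dist(x_1,\partial\Om)$. For $0<\lambda\le1$, convexity gives $B_{\lambda\delta}(\lambda x_1)\subset\Om$. So \eqref{slope} applies to the point $\lambda x_1$ with radius $\lambda\delta$, and yields
\[
\varphi'(\lambda)\le c_0\,\delta^\a\int_0^\lambda s^\a\varphi_0''(s)\,ds.
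\]
By Lemma \ref{lem_V0} we have $\varphi_0''\le0$. This proves the monotonicity.

On $[0,1]$ we have $(1-s)s^\a\ge4^{-\a}\left(\frac14-|s-\frac12|\right)_+$. Integrating in $\lambda$, we get
\begin{align*}
\varphi(1)-\varphi(0)&\le c_0\,\delta^\a\int_0^1(1-s)s^\a\varphi_0''(s)\,ds\\
&\le4^{-\a}c_0\,\delta^\a\left(\varphi_0(\tfrac14)+\varphi_0(\tfrac34)-2\varphi_0(\tfrac12)\right),
\end{align*}
which is \eqref{decay}.
\end{proof}

\begin{corollary}\label{cor_center}
The potential $V^{(\a)}_\Om$ has exactly one critical point, which is the center.
\end{corollary}
\begin{proof}
By \eqref{decay} and Lemma \ref{lem_V0}, the value at a critical point is strictly larger than the value at any other interior point. All critical points are interior points.
\end{proof}

\section{The Brunn--Minkowski inequality}

\subsection{Asymptotic behavior of elongated bodies}

Let $\Om_0$ and $\Om_1$ be convex bodies in $\RR^m$, and put $\Om_s=(1-s)\Om_0+s\Om_1$. As in the classical passage between Brunn's theorem and the Brunn--Minkowski inequality, we regard the $\Om_s$ as slices of one convex body. For $R>0$ put
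\[
C_R=\{(y,Rs)\,|\,0\le s\le1,\ y\in\Om_s\}\subset\RR^{m+1}.
\]
The potentials of $C_R$ are taken in $\RR^{m+1}$. Put
\[
\gamma=\int_\RR(1+\tau^2)^{(\a-m-1)/2}\,d\tau,\qquad\gamma_0=\int_\RR(1+\tau^2)^{-(m+1)/2}\,d\tau.
\]

\begin{lemma}\label{lem_long}
As $R\to\infty$ the following hold.
\begin{enumerate}
\item $V^{(\a)}_{C_R}(x,Rs)\le\gamma V^{(\a)}_{\Om_s}(x)+o(1)$, uniformly in $x\in\RR^m$ and $s\in[0,1]$.
\item For fixed $s\in(0,1)$, $V^{(\a)}_{C_R}(x,Rs)\to\gamma V^{(\a)}_{\Om_s}(x)$ uniformly in $x$.
\item Suppose $(x_R,s_R)\to(x,s)$, where $0<s<1$ and $x$ is an interior point of $\Om_s$. Then $(x_R,Rs_R)$ lies in $C_R$, at a distance from $\partial C_R$ that is bounded below. If $(x'_R,s'_R)\to(x',s')$ is another such sequence, then
\[
V^{(0)}_{C_R}(x_R,Rs_R)-V^{(0)}_{C_R}(x'_R,Rs'_R)\longrightarrow\gamma_0\left(V^{(0)}_{\Om_s}(x)-V^{(0)}_{\Om_{s'}}(x')\right).
\]
\end{enumerate}
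\end{lemma}
\begin{proof}
We have
\[
V^{(\a)}_{C_R}(x,Rs)=\int_{-Rs}^{R(1-s)}\int_{\Om_{s+\tau/R}}\left(|x-y|^2+\tau^2\right)^{(\a-m-1)/2}d\mu(y)\,d\tau.
\]
Since $\mu(\Om_s\triangle\Om_{s'})\le C|s-s'|$, replacing $\Om_{s+\tau/R}$ by $\Om_s$ changes this by at most
\[
\int_\RR\int_{B(R,\tau)}\left(|y|^2+\tau^2\right)^{(\a-m-1)/2}d\mu(y)\,d\tau,
\]
where $B(R,\tau)$ is the ball about $0$ of volume $C\min\{1,|\tau|/R\}$. This error does not depend on $(x,s)$, and it tends to $0$ by dominated convergence.

Extending the $\tau$-integral to $\RR$ then gives $\gamma V^{(\a)}_{\Om_s}(x)$. The added part is non-negative, and it is $O(R^{\a-m})$ uniformly in $x$ when $s\in(0,1)$ is fixed. This proves (1) and (2).

For (3), put $A_R=C_R-(x_R,Rs_R)$ and $A'_R=C_R-(x'_R,Rs'_R)$. For large $R$ these sets contain a fixed ball about $0$ and lie in a fixed cylinder $\{|y|\le C\}$. By the definition of $V^{(0)}$, the difference in question equals
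\[
\int_{\RR^{m+1}}\left(\chi_{A_R}-\chi_{A'_R}\right)|Y|^{-m-1}\,d\mu(Y).
\]
The two characteristic functions converge almost everywhere to those of $(\Om_s-x)\times\RR$ and $(\Om_{s'}-x')\times\RR$. The function $|Y|^{-m-1}$ is integrable over the cylinder minus the ball, so we may pass to the limit. Integrating in the last variable gives the claim.
\end{proof}

\subsection{The inequality and its equality case}

\begin{theorem}\label{thm_BM}
Let $\a$ be an integer with $2\le\a\le m-1$. Any two convex bodies $\Om_0$ and $\Om_1$ in $\RR^m$ satisfy
\[
\Mm(\Om_0+\Om_1)^{1/\a}\ge\Mm(\Om_0)^{1/\a}+\Mm(\Om_1)^{1/\a}.
\]
Equality holds if and only if $\Om_1=t\,\Om_0+z$ for some $t>0$ and $z\in\RR^m$.
\end{theorem}
\begin{proof}
The functional $\Mm$ is translation invariant and homogeneous of degree $\a$, so homothetic bodies give equality. Put $M(s)=\Mm(\Om_s)$. By homogeneity it suffices to assume $M(0)=M(1)=1$ and to prove two statements:
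\begin{itemize}
\item $M(s)\ge1$ on $[0,1]$;
\item if $M(s)=1$ for some $s\in(0,1)$, then $\Om_1$ is a translate of $\Om_0$.
\end{itemize}
Let $(z_R,Rs_R)$ be the center of $C_R$.

\smallskip
(1) Put $M_R(s)=\max_{x\in\Om_s}V^{(\a)}_{C_R}(x,Rs)$. By Theorem \ref{thm_decay} in $\RR^{m+1}$ and continuity, the potential of $C_R$ does not decrease as we move along a segment from any point of $C_R$ to the center. Hence $M_R$ is non-decreasing on $[0,s_R]$ and non-increasing on $[s_R,1]$. In particular,
\[
M_R(s)\ge\min\{M_R(s'),M_R(s'')\}\qquad(0<s'<s<s''<1).
\]
By Lemma \ref{lem_long} (2), $M_R\to\gamma M$ on $(0,1)$, so $M$ satisfies the same inequality. Letting $s'\to0$ and $s''\to1$ gives $M(s)\ge1$. This proves the inequality of the theorem for all pairs of bodies.

\smallskip
(2) By that inequality, $M^{1/\a}$ is concave. So if $M=1$ at an interior point of $[0,1]$, then $M\equiv1$. Assume this, and pass to a sequence $R\to\infty$ along which $(z_R,s_R)\to(z_*,s_*)$. Then $z_*\in\Om_{s_*}$.

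Choose $s\in(0,1)$ with $s\ne s_*$, and let $x$ be the center of $\Om_s$. By Lemma \ref{lem_long} (1) and (2),
\[
\limsup_{R\to\infty}\left(V^{(\a)}_{C_R}(z_R,Rs_R)-V^{(\a)}_{C_R}(x,Rs)\right)\le\gamma-\gamma=0.
\]
For $0<\lambda<1$ put
\[
A_\lambda=\Om_{(1-\lambda)s_*+\lambda s}-\big((1-\lambda)z_*+\lambda x\big).
\]
These bodies contain $0$ in their interiors, and $A_{1/2}=(A_{1/4}+A_{3/4})/2$.

Apply \eqref{decay} to $C_R$, with $x_0=(z_R,Rs_R)$ and $x_1=(x,Rs)$. The constant does not depend on $R$, and $\dist(x_1,\partial C_R)$ is bounded below. By Lemma \ref{lem_long} (3) we obtain in the limit
\[
2V^{(0)}_{A_{1/2}}(0)-V^{(0)}_{A_{1/4}}(0)-V^{(0)}_{A_{3/4}}(0)\le0.
\]
Lemma \ref{lem_V0} now gives $A_{1/4}=A_{3/4}$. In terms of support functions, this says that $(s-s_*)(h_{\Om_1}-h_{\Om_0})$ is linear. Thus $\Om_1$ is a translate of $\Om_0$.
\end{proof}

\begin{remark}\rm
By Corollary \ref{cor_center}, the center of an origin-symmetric body is the origin. So for such bodies Theorem \ref{thm_BM} is the inequality of \cite{SZ} at integer orders. That result is not used in our proof.
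\end{remark}

\subsection{Log-concave densities}

The Riesz kernel is not log-concave, so Pr\'ekopa's theorem does not apply to it. The following substitute holds once we maximize over the position of the pole.

\begin{corollary}\label{cor_prekopa}
Let $p$ be an integer with $1\le p\le m-1$, and let $f:\RR\times\RR^m\to[0,\infty)$ be log-concave. Put
\[
N(s)=\sup_{x\in\RR^m}\int_{\RR^m}\frac{f(s,y)}{|x-y|^p}\,d\mu(y).
\]
If $N(s_0)>0$, $N(s_1)>0$ and $0<\lambda<1$, then
\[
N((1-\lambda)s_0+\lambda s_1)\ge N(s_0)^{1-\lambda}N(s_1)^\lambda.
\]
\end{corollary}
\begin{proof}
Put $\phi_j=1+j^{-1}\log f$. The functions $f_j=(\phi_j)_+^j\,\chi_{\{|y|\le j\}}$ increase to $f$, so it suffices to treat $f_j$ for large $j$. Since $\phi_j$ is concave, the set
\[
K^\e_s=\overline{\{(y,z)\in\RR^m\times\RR^j\,|\,|y|\le j,\ |z|\le\e\phi_j(s,y)\}}
\]
is a convex body for $s=s_0,s_1$. Moreover,
\[
K^\e_{(1-\lambda)s_0+\lambda s_1}\supset(1-\lambda)K^\e_{s_0}+\lambda K^\e_{s_1}.
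\]
Take $\a=m+j-p$, and let $\omega_j$ be the volume of the unit ball of $\RR^j$. Then
\[
\e^{-j}\,V^{(\a)}_{K^\e_s}(x,z)\le\omega_j\int_{\RR^m}\frac{f_j(s,y)}{|x-y|^p}\,d\mu(y)
\]
for all $(x,z)$. For $z=0$ the left side converges to the right side as $\e\to0$. Hence $\e^{-j}\Mm(K^\e_s)$ converges to $\omega_j$ times the function $N(s)$ formed with $f_j$. Now apply Theorem \ref{thm_BM} in $\RR^{m+j}$ and the arithmetic-geometric mean inequality.
\end{proof}

\section{The Minkowski problem}

\subsection{Definition and first variation}

\begin{definition}\rm
Let $\Om$ be a convex body with $0$ in its interior. Define a measure on $S^{m-1}$ by
\[
S^{(\a)}_\Om(E)=\int_{\{y\in\partial\Om\,|\,n(y)\in E\}}|y|^{\a-m}\,d\sigma(y).
\]
\end{definition}

Up to a constant, this is the $L_p$ dual curvature measure of \cite{LYZ} with $p=1$ and $q=\a$. For a smooth body with positive curvature, its density is the left side of \eqref{MA}. It is homogeneous of degree $\a-1$ in $\Om$.

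By \eqref{bdry1} and Corollary \ref{cor_center},
\begin{equation}\label{centered}
\int\theta\,dS^{(\a)}_\Om(\theta)=0\quad\Longleftrightarrow\quad0\mbox{ is the center of }\Om.
\end{equation}
In that case \eqref{bdry2} gives
\begin{equation}\label{euler}
\int h_\Om\,dS^{(\a)}_\Om=\a\,\Mm(\Om).
\end{equation}

We use the variational formula of Huang, Lutwak, Yang and Zhang \cite[Section 4]{HLYZ}. For a continuous function $\phi$ on $S^{m-1}$, let
\[
\Om[t]=\{y\,|\,y\cdot\theta\le h_\Om(\theta)+t\phi(\theta)\mbox{ for all }\theta\}.
\]
Then
\begin{equation}\label{variation}
\frac d{dt}\Big|_{t=0}V^{(\a)}_{\Om[t]}(0)=\int\phi\,dS^{(\a)}_\Om.
\end{equation}

\begin{proposition}\label{prop_first}
Let $\Om$ be a convex body with center $0$. For every convex body $\Om'$,
\[
\frac1\a\int h_{\Om'}\,dS^{(\a)}_\Om\ge\Mm(\Om)^{1-1/\a}\,\Mm(\Om')^{1/\a},
\]
with equality if and only if $\Om$ and $\Om'$ are homothetic.
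\end{proposition}
\begin{proof}
By \eqref{centered} we may translate $\Om'$ so that it contains $0$. Let $x_t$ be the center of $\Om+t\Om'$, and put
\[
E(t)=V^{(\a)}_{\Om+t\Om'}(0)-V^{(\a)}_\Om(0).
\]
The potentials converge uniformly as $t\to+0$, and the center of $\Om$ is unique. Hence $x_t\to0$, and therefore
\[
E(t)\le\Mm(\Om+t\Om')-\Mm(\Om)\le\int_{(\Om+t\Om')\setminus\Om}|y-x_t|^{\a-m}\,d\mu(y)=(1+o(1))E(t).
\]
Put $F(t)=\Mm(\Om+t\Om')^{1/\a}$. By \eqref{variation},
\[
F'(+0)=\frac1\a\,\Mm(\Om)^{1/\a-1}\int h_{\Om'}\,dS^{(\a)}_\Om.
\]
By Theorem \ref{thm_BM}, $F$ is concave and
\[
F'(+0)\ge F(1)-F(0)\ge\Mm(\Om')^{1/\a}.
\]
Equality forces equality in Theorem \ref{thm_BM}, so the bodies are homothetic. Conversely, for homothetic bodies $F$ is affine and equality holds.
\end{proof}

\subsection{Existence and uniqueness}

\begin{theorem}\label{thm_Mink}
Let $\a$ be an integer with $2\le\a\le m-1$. Let $\nu$ be a finite Borel measure on $S^{m-1}$ which is not concentrated on a great subsphere and satisfies $\int\theta\,d\nu(\theta)=0$. Then there is exactly one convex body $\Om$ with $0$ in its interior such that
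\[
S^{(\a)}_\Om=\nu.
\]
The map $\Om\mapsto S^{(\a)}_\Om$ is a bijection from the convex bodies with center $0$ onto the set of such measures.
\end{theorem}
\begin{proof}
(1) Existence is obtained by Aleksandrov's variational method. The functional $I(\Om)=\int h_\Om\,d\nu$ is translation invariant. Comparing $\Om$ with a segment inside it, we get
\[
I(\Om)\ge\frac12\,\mathrm{diam}(\Om)\,\min_{|e|=1}\int|\theta\cdot e|\,d\nu(\theta),
\]
and the minimum is positive. By Blaschke's selection theorem, $\Mm$ attains its maximum among compact convex sets with $I=1$. A maximizer $\Om$ has $\Mm(\Om)>0$, so it is a convex body. Translate it so that its center is $0$.

For continuous $\phi$ and small $|t|$ we have $I(\Om[t])\le1+t\int\phi\,d\nu$. Hence
\[
V^{(\a)}_{\Om[t]}(0)\le\Mm(\Om[t])\le\Mm(\Om)\left(1+t\int\phi\,d\nu\right)^\a,
\]
with equality at $t=0$. By \eqref{variation}, $S^{(\a)}_\Om=\a\Mm(\Om)\,\nu$. Since $\a\ne1$, a dilate of $\Om$ solves the problem.

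\smallskip
(2) Suppose that $S^{(\a)}_\Om=S^{(\a)}_{\Om'}=\nu$. By \eqref{centered}, both bodies have center $0$. By \eqref{euler} and Proposition \ref{prop_first},
\[
\Mm(\Om')=\frac1\a\int h_{\Om'}\,dS^{(\a)}_\Om\ge\Mm(\Om)^{1-1/\a}\,\Mm(\Om')^{1/\a}.
\]
So $\Mm(\Om')\ge\Mm(\Om)$. Exchanging the bodies shows that equality holds. Thus they are homothetic and have the same extreme value, so they are translates. They also have the same center, so they coincide.

\smallskip
(3) The measure $S^{(\a)}_\Om$ has the same support as the surface area measure of $\Om$, so it is never concentrated on a great subsphere. Together with \eqref{centered}, this gives the last statement.
\end{proof}

The assumption that $\a$ is an integer enters the proofs of Theorems \ref{thm_BM} and \ref{thm_Mink} only through Theorem \ref{thm_decay}, used in dimensions $m$ and $m+1$. An affirmative answer to the following question would extend both theorems, and would prove O'Hara's conjecture, for all $1<\a<m$.

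\begin{problem}\rm
Does Theorem \ref{thm_decay} hold for every real $\a$ with $1<\a<m$?
\end{problem}

\end{document}
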